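\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{assRE}{Assumption (RE)}
\newtheorem*{assTT}{Assumption (TT)}
\newtheorem*{assA}{Assumption (A)}
\newtheorem*{assB}{Assumption (B)}
\newtheorem*{assC}{Assumption (C)}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
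\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Sine}{\mathrm{Sine}_1}

\title{Bulk Universality without a Rate of Correlation Decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 15B52, 37A50}
\keywords{Bulk universality, correlated random matrix, relative entropy, minor process}

\begin{document}
\begin{abstract}
We prove GOE gap statistics for real symmetric random matrices with no quantitative control on the dependence between their entries. If an arbitrary $N\times N$ ensemble has relative entropy $o(N^2)$ with respect to a Wigner ensemble, then all but $o(N)$ of its leading minors have these statistics. The same conclusion holds when the matrix is filled row by row with a stationary sequence that has a trivial tail, finite variance and a spectral density bounded from below. The main new tool is a conservation law for the modulus of the Stieltjes transform along the minor process.
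\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Wigner--Dyson--Mehta conjecture asserts that the spacings between neighbouring eigenvalues of a large disordered matrix depend only on its symmetry class. Independence of the entries plays no role in the physical reasoning behind it. One would therefore like to know how much dependence the conjecture tolerates. In this paper we show that, for the empirical distribution of the gaps in most dimensions, purely qualitative conditions of an entropic or ergodic nature suffice.

For Wigner matrices the conjecture was settled by Erd\H os, Schlein, Yau and their collaborators, and by Tao and Vu; see \cite{ESY,TV,EY}. Correlations of finite range were treated by Che \cite{Che}, and rapidly decaying ones by Ajanki, Erd\H os and Kr\"uger \cite{AEK}. Erd\H os, Kr\"uger and Schr\"oder \cite{EKS} reached polynomial decay. Their basic hypothesis is $\rho$-mixing with exponent $s>12$, together with bounds on all moments and a tree decay of all higher cumulants. Edges and cusps were treated later under quantitative hypotheses of a similar kind \cite{AEKS,EHR}. Adhikari and Lemm \cite{AL} proved universality for a matrix built from a smooth observable along an orbit of the doubling map. They asked for an extension to other dynamical systems and suggested quantitative mixing as a hypothesis. All these proofs begin with a local law whose error is a negative power of $N$, and this is why they need a rate. Conditions without a rate have been used for the global eigenvalue density \cite{BMP,MP}, but to our knowledge not for local statistics.

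We treat two such conditions. The first is that the law of the matrix has relative entropy $o(N^2)$ with respect to a Wigner ensemble. It imposes no structure on the dependence, and it cannot be relaxed to $O(N^2)$. The second is that the entries are read from a stationary sequence with trivial tail, satisfying the fullness condition of \cite{EKS}. Here two moments suffice, the covariances may decay arbitrarily slowly, and a single entry may determine many others. This covers square integrable observables of all exact maps, subject to fullness, and gives an averaged answer to the real symmetric version of the question in \cite{AL}.

The price for this generality is a weaker form of universality than in \cite{EKS}. We average over the eigenvalue label, obtain no rate of convergence, and exclude a vanishing proportion of the dimensions. Under the entropy condition this exclusion is necessary. We do not treat macroscopic correlations between adjacent rows or a general expectation matrix, so our results do not contain those of \cite{EKS}.

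In the proof we reveal the matrix one row at a time. Either condition implies that the overlaps of a new row with most eigenvectors of the preceding minor are asymptotically independent Gaussians. We then show that $k$ rows with exactly Gaussian overlaps create GOE statistics, provided that $k$ is large and the initial spectrum has a regular density on the scale of $k$ spacings. Since there is no rate, $k$ has to grow arbitrarily slowly with $N$. The main difficulty is thus a local law on every scale $\eta\gg1/N$. The usual bootstrap would lose an error $o(1)$ on each of $\log N$ dyadic scales. Moreover, the self-consistent equation for the resolvent is unavailable, because we know nothing about a row conditionally on the later ones.

We replace the bootstrap by a single inequality. Locally, the Stieltjes transform of the minor of size $tN$, shifted by a real constant, is an approximate solution of the complex Burgers equation $\partial_ts=-\partial_z\log s$. With $z=x+\ii y$ and $\theta=\arg s$, this equation implies
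\begin{equation}\label{cons}
\partial_t|s|+\partial_y\sin\theta-\partial_x\cos\theta=0 .
\end{equation}
The area integral of $|s|$ is determined by the global law. Integrating \eqref{cons} therefore shows that $\sin\theta$ has the same mean on microscopic and on macroscopic scales. As $\theta$ is harmonic and the sine is strictly concave on $[0,\pi]$, it follows that $\theta$ does not fluctuate in between. The flux in \eqref{cons} is bounded, which allows us to sum the errors of all scales at once by the Littlewood--Paley inequality.

Several other ingredients come from earlier work. The Markov chain with Gaussian overlaps is the bead process of Najnudel and Vir\'ag \cite{NV}, which Huang \cite{Hu} identified in the minors of Wigner matrices. The idea of producing universality by appending a few Gaussian rows appears in the work of Himwich \cite{Hi}, who uses determinantal formulas for complex Wigner matrices; see also \cite{GP}. To identify the limit we use the characterization of the sine process by loop equations due to Bourgade and Huang \cite{BH}. A passage from Gaussian eigenvectors to these equations was used for regular graphs in \cite{HHW}.

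The results are stated in Section \ref{sec main}. Section \ref{sec rank} deals with Gaussian perturbations of large finite rank, and Section \ref{sec global} with the global scale and the overlaps. The local law is proved in Section \ref{sec local} and universality in Section \ref{sec univ}.

\section{Main results}\label{sec main}

Let $W=W^{(N)}=(w_{ab})$ be a real symmetric $N\times N$ random matrix and $W_n$ its upper left $n\times n$ minor. Given the eigenvalues $\lambda_1\le\dots\le\lambda_n$ of $W_n$ and $L=\lfloor\sqrt n\rfloor$, we measure each gap in units of the local mean spacing,
\[
\gamma_i:=\frac{L(\lambda_{i+1}-\lambda_i)}{\lambda_{i+L}-\lambda_i},\qquad
\cG(W_n):=\frac1n\sum_{i=1}^n\delta_{(\gamma_i,\gamma_{i+1},\dots)} .
\]
We put $\gamma_i=0$ where the quotient is undefined. Let $\Sine$ be the bulk limit point process of the GOE, with unit intensity unless stated otherwise. It is simple, stationary and ergodic. Let $\cG_{\rm GOE}$ be the law of its consecutive gaps under the Palm measure; the first marginal is the Gaudin--Mehta distribution. We fix a bounded metric for weak convergence of probability measures on $\R^{\mathbb N}$ and set
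\[
\Delta(W_n):=\operatorname{dist}\big(\cG(W_n),\cG_{\rm GOE}\big).
\]

\subsection{Notations and conventions}
The open upper half plane is denoted by $\HH$. We write $|v|$ for the Euclidean norm of a vector, and $\|B\|$, $\|B\|_{\rm hs}$, $\|B\|_1$ for the operator, Hilbert--Schmidt and trace norms of a matrix. We set $\av B:=N^{-1}\Tr B$ whatever the size of $B$. Vectors and matrices are padded with zeros when necessary. The row added to $W_n$ is
\[
x_{n+1}:=(w_{n+1,1},\dots,w_{n+1,n})\in\R^n .
\]
A \emph{Nevanlinna function} is a holomorphic function $h$ on $\HH$ with $\Im h\ge0$. It satisfies
\begin{equation}\label{nev}
|h'(z)|\le\frac{\Im h(z)}{\Im z},\qquad |h''(z)|\le\frac{2\Im h(z)}{(\Im z)^2}.
\end{equation}

\subsection{Assumptions}
We consider two alternative hypotheses.

\begin{assRE}[Small relative entropy]
Let $\mathbf Q_N$ be the law of a real symmetric Wigner matrix with fixed centred sub-Gaussian distributions on and off the diagonal, the latter of variance one. The relative entropy of the law of $W^{(N)}$ with respect to $\mathbf Q_N$ is $o(N^2)$.
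\end{assRE}

\begin{assTT}[Trivial tail]
We have $w_{ab}=X_{a(a-1)/2+b}$ for $b\le a$, where $(X_j)_{j\in\mathbb Z}$ is a centred, square integrable, strictly stationary sequence. The $\sigma$-algebra $\bigcap_{d}\sigma(X_j:j\le-d)$ is trivial, and the spectral density of the sequence is bounded from below by a positive constant.
\end{assTT}

A spectral density always exists when the tail is trivial. The lower bound on it is the fullness condition of \cite{EKS} for this ensemble, and it corresponds to the admissibility condition of \cite{AL}.

\subsection{Universality}

\begin{theorem}[Bulk universality]\label{main}
Under either of Assumptions (RE) and (TT),
\begin{equation}\label{concl}
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\E\Delta\big(W^{(N)}_n\big)=0 .
\end{equation}
\end{theorem}

Under (TT) the minor $W_n$ does not depend on $N$, so we obtain the following.

\begin{corollary}[Stationary entries]\label{cor TT}
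Under Assumption (TT) there is a deterministic set of integers of density one along which $\cG(W^{(N)})\to\cG_{\rm GOE}$ in probability.
\end{corollary}

\begin{corollary}[Universality at speed $N^2$]\label{cor LD}
For every $\epsilon>0$ there is $\delta>0$ such that, for large $N$,
\[
\mathbf Q_N\Big(\#\{n\le N:\Delta(W_n)\ge\epsilon\}\ge\epsilon N\Big)\le e^{-\delta N^2}.
\]
\end{corollary}

\begin{proof}
Otherwise the event has probability $e^{-o(N^2)}$ along a subsequence. Conditioned on it, $\mathbf Q_N$ satisfies (RE) and violates \eqref{concl}. This is impossible, since the proof of Theorem \ref{main} applies along any subsequence.
\end{proof}

\begin{remark}
The order $N^2$ is optimal, as a random sign matrix is constant with probability $e^{-O(N^2)}$. Exceptional minors cannot be avoided under (RE). Indeed, take a matrix with Haar orthogonal eigenvectors and independent GUE eigenvalues, scaled to have the same limiting density as the GOE. By Mehta's integral its relative entropy with respect to the GOE is $O(N)$, yet its gaps are those of the GUE. We do not know whether exceptional dimensions occur under (TT).
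\end{remark}

\subsection{Relaxed assumptions on the rows}
The proof uses only the following three conditions. They refer to a filtration $(\cF_n)_{n\le N}$, possibly depending on $N$, such that $W_n$ is $\cF_n$-measurable.

\begin{assA}[Fullness]
$\Sigma_n$ is the $n\times n$ Toeplitz matrix of a fixed even integrable function $f$ on the circle, and $f\ge f_0$ for a constant $f_0>0$.
\end{assA}

\begin{assB}[Law of large numbers for one row]
With the supremum taken over $\cF_n$-measurable matrices with $\|B\|\le1$,
\[
\lim_{N\to\infty}\frac1{N^2}\sum_{n<N}\Big(\E w_{n+1,n+1}^2+\sup_B\E\big|x_{n+1}^tBx_{n+1}-\Tr\Sigma_nB\big|\Big)=0 .
\]
\end{assB}

\begin{assC}[Central limit theorem in most directions]
For every $\theta\in\R$,
\[
\lim_{\delta\to0}\limsup_{N\to\infty}\frac1{N^2}\sum_{n<N}\sup_{(v_i)}\E\sum_i
\Big|\E\big[e^{\ii\theta v_i^tx_{n+1}}\,\big|\,\cF_n\big]-e^{-\theta^2v_i^t\Sigma_nv_i/2}\Big|=0 .
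\]
The supremum is over $\cF_n$-measurable orthonormal families in $\R^n$, of possibly random size, with $\|v_i\|_\infty\le\delta$.
\end{assC}

\begin{theorem}\label{general}
Assumptions (A), (B) and (C) imply \eqref{concl}.
\end{theorem}

In Appendix \ref{app} we show that each of (RE) and (TT) implies (A)--(C), so Theorem \ref{main} follows from Theorem \ref{general}.

\subsection{Some examples}

\begin{example}[Large families of graphs]
The uniform distribution on \emph{any} set of $2^{(1-o(1))N^2/2}$ symmetric sign matrices satisfies (RE).
\end{example}

\begin{example}[Logarithmic decay]
Let $X_j$ be the signs of a stationary standard Gaussian sequence with covariance $1/(2\log(e+|j|))$ at lag $j\ne0$. The Gaussian sequence has a spectral density bounded from below, and hence a trivial tail. The signs inherit both properties, and their covariances are of order $1/\log|j|$.
\end{example}

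\begin{example}[Chaotic maps]
Let $T$ be an exact measure preserving map of a probability space, for instance the doubling map or the Gauss map. Let $\varphi\in L^2$ be real and centred, with spectral density bounded from below. The time reversal of $(\varphi\circ T^j)$ satisfies (TT). Reversing the order of the indices, we see that Corollary \ref{cor TT} holds for the symmetric matrix whose upper triangle is filled row by row with $\varphi(x),\varphi(Tx),\varphi(T^2x),\dots$. Finite-valued observables of $K$-automorphisms also have trivial tails, as do strongly mixing sequences with an arbitrary rate.
\end{example}

\section{Gaussian perturbations of large finite rank}\label{sec rank}

The large parameter in this section is $k$. We use the following special case of \cite[Theorem 1.9]{BH}.

\begin{theorem}[Bourgade--Huang]\label{thm BH}
Let $s=s^{(k)}$ be a sequence of random functions $s(z)=b+\sum_i(p_i-z)^{-1}$, with real $b$ and finitely many real $p_i$, such that $s(z)$ has finite moments of all orders. Suppose that for every $r\ge0$, uniformly for $z,w_1,\dots,w_r$ in compact subsets of $\CC\setminus\R$,
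\[
\E\bigg[\big(s(z)^2+s'(z)+1\big)\prod_{j}s(w_j)+2\sum_j\partial_{w_j}\frac{s(z)-s(w_j)}{z-w_j}\prod_{l\ne j}s(w_l)\bigg]\to0 .
\]
Then $\sum_i\delta_{p_i}$ converges in law, in the vague topology, to $\Sine$ with intensity $1/\pi$.
\end{theorem}

For each $k$ let $D=\operatorname{diag}(d_i)$ be a deterministic real matrix of any finite size, and let $c=c(k)\in\R$. Let $Y$ have $k$ independent standard Gaussian columns $y_1,\dots,y_k$. Define
\begin{equation}\label{ideal}
s_0(z):=c+\Tr(D-z)^{-1},\qquad R(z):=c+Y^t(D-z)^{-1}Y,\qquad s:=s_0-(\log\det R)' .
\end{equation}

\begin{proposition}\label{rank}
Suppose that $s_0(kz)\to\zeta$ locally uniformly in $z\in\HH$, for a constant $\zeta\in\HH$. Let $U$ be independent of $Y$ and uniform on $[-\sqrt k,\sqrt k]$. Then the poles of $s(U+\cdot)$, counted with multiplicity, converge in law to $\Sine$ with intensity $\Im\zeta/\pi$.
\end{proposition}

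By Stieltjes inversion, at least $2k$ of the $d_i$ lie in $[-Ck,Ck]$ for large $k$. Hence $\Im R>0$ almost surely and $s$ is continuous in $c$, so we may assume $c\ne0$. Put
\[
A_j:=D+\frac1c\sum_{a\le j}y_ay_a^t,\qquad s_j(z):=c+\Tr(A_j-z)^{-1},\qquad F_j(z):=c+y_j^t(A_{j-1}-z)^{-1}y_j .
\]
Then $s_j=s_{j-1}-F_j'/F_j$ and $s_k=s$. In particular $|s_j-s_{j-1}|\le1/\Im z$ by \eqref{nev}. With $G(z):=(A_k-z)^{-1}$, Woodbury's formula gives
\[
T:=R^{-1}=c^{-1}-c^{-2}Y^tGY,\qquad q:=-\frac1k\Tr T=-\frac1c+\Tr QG,\qquad Q:=\frac{YY^t}{kc^2}.
\]
The function $q$ is Nevanlinna, and each $T_{aa}$ has the law of $1/F_k$. We write $Z\prec\Phi$ or $Z=O_\prec(\Phi)$ if $\P(|Z|>k^\epsilon\Phi)\le k^{-p}$ for all $\epsilon,p>0$ and large $k$.

\subsection{A priori estimates}
The first lemma is a discrete version of the method of characteristics, cf.\ \cite{HL}.

\begin{lemma}\label{apriori}
There are deterministic $\zeta_k\to\zeta$ such that, for every fixed $\eta_*>0$,
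\[
|s(z)-\zeta_k|+|q(z)+1/\zeta_k|\prec(\Im z)^{-1/2}
\]
uniformly in $|z|\le k^{2/3}$, $\Im z\ge\eta_*$. In this domain the $L^p$ norms of $s(z)$ and $q(z)$ are $O(k^C)$ for each fixed $p$, with $C$ independent of $p$.
\end{lemma}

\begin{proof}
Fix a small $\epsilon>0$. We have $\|(A_{j-1}-z)^{-1}\|_{\rm hs}^2=\Im s_{j-1}(z)/\Im z$. The moment bounds for Gaussian quadratic forms therefore show that, with probability $1-O(k^{-p})$ for every $p$,
\begin{equation}\label{HW}
|F_j(z)-s_{j-1}(z)|\le k^\epsilon\Big(\frac{\Im s_{j-1}(z)}{\Im z}\Big)^{1/2}\qquad(j\le k,\ |z|\le k^2,\ \Im z\ge1).
\end{equation}
Uniformity in $z$ follows from the mean value inequality on discs of radius $1/2$, on which the right side varies by a bounded factor. We work on this event.

Let $\delta=\Im\zeta/4$ and $\mathcal D=\{|z|\le4k/\delta,\ \Im z\ge k^{3\epsilon}\}$. For large $k$ the map $v\mapsto s_0(-k/v)$ is a contraction of the disc $|v-\zeta|\le2\delta$. Its fixed point $\zeta_k$ tends to $\zeta$.

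Suppose that $z\in\mathcal D$ and $|s(z)-\zeta|\le\delta$. Define recursively
\[
z_k=z,\qquad v_j=s_j(z_j),\qquad z_{j-1}=z_j-1/v_j,\qquad\eta_j=\Im z_j .
\]
As long as $v_k,\dots,v_j$ lie in the disc, we have $\eta_j\ge\eta_k+(k-j)/C$ and $|z_j|\le Ck$. By \eqref{nev}, \eqref{HW} and Cauchy's estimate,
\[
F_j(z_j)=v_j+O(k^\epsilon\eta_j^{-1/2}),\qquad F_j'(z_j)=s_{j-1}'(z_j)+O(k^\epsilon\eta_j^{-3/2}).
\]
Near $z_j$ we also have $s'_{j-1}=O(\eta_j^{-1})$ and $s''_{j-1}=O(\eta_j^{-2})$. Taylor's formula gives
\[
v_{j-1}=v_j+\frac{F_j'(z_j)}{F_j(z_j)}-\frac{s_{j-1}'(z_j)}{v_j}+O(\eta_j^{-2})=v_j+O(k^\epsilon\eta_j^{-3/2}).
\]
These errors sum to $O(k^\epsilon\eta_k^{-1/2})=o(1)$, so all $v_j$ stay in the disc. Consequently
\[
s(z)=s_0(z_0)+O(k^\epsilon\eta_k^{-1/2}),\qquad \frac{z_0}k=\frac zk-\frac1{s(z)}+O(k^\epsilon\eta_k^{-1/2}).
\]
The derivative of $s_0(k\,\cdot)$ tends to zero on compact subsets of $\HH$. Subtracting the equation for $\zeta_k$, we find
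\begin{equation}\label{boot}
|s(z)-\zeta_k|\le Ck^\epsilon(\Im z)^{-1/2}+o(1)\,|z|/k=o(1).
\end{equation}
The premise $|s(z)-\zeta|\le\delta$ holds at $z=4\ii k/\delta$, because $|s-s_0|\le k/\Im z$. By continuity, \eqref{boot} holds throughout the connected set $\mathcal D$.

For $|z|\le k^{2/3}$ we have $|z|/k\le(\Im z)^{-1/2}$. This gives the bound on $s$ for $\Im z\ge k^{3\epsilon}$, up to a factor $Ck^\epsilon$. The same bound on $q$ follows from \eqref{HW} with $j=k$. For $\eta_*\le\Im z\le k^{3\epsilon}$ both functions are $O(k^{3\epsilon})$ by \eqref{nev}. Since $\epsilon$ is arbitrary, the first claim follows.

Finally, $|s|\le|s_0|+k/\eta_*\le k^C$ by \eqref{nev}. By interlacing, $A_{k-1}$ has at least $k$ eigenvalues in $[-Ck,Ck]$. Thus $\Im F_k$ is at least $k^{-C}$ times a $\chi^2$ variable with $k$ degrees of freedom. This bounds the moments of every $T_{aa}$, and hence those of $q$.
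\end{proof}

The moment bounds allow us to take expectations of the estimates below. Set $\alpha:=|\zeta_k|^{-2}$ and
\[
e(z):=q(z)-\alpha\big(s(z)-2\Re\zeta_k\big).
\]
Lemma \ref{apriori} gives $e(z)\prec(\Im z)^{-1/2}$. We now show that $e$ is small even on the scale of single eigenvalues.

\begin{lemma}\label{weights}
Uniformly for $z$ in compact subsets of $\CC\setminus\R$, we have $\E|e(U+z)|\prec k^{-1/12}$.
\end{lemma}

\begin{proof}
Let $\eta=\sqrt k$, and first evaluate all functions at $\ii\eta$. We claim that
\begin{equation}\label{Zbound}
\E\mathcal Z\prec\eta^{-3/2},\qquad\mathcal Z:=\Tr\big[(Q-\alpha)\Im G\big]^2 .
\end{equation}
We have $2(\Im G)^2=\eta^{-1}\Im G-\Re G^2$, and $s',q'\prec\eta^{-3/2}$ by Cauchy's estimate. Hence
\[
\Tr(\Im G)^2=\frac{\Im\zeta_k}{2\eta}+O_\prec(\eta^{-3/2}),\qquad
\Tr Q(\Im G)^2=\frac{\alpha\Im\zeta_k}{2\eta}+O_\prec(\eta^{-3/2}).
\]
The remaining term is $\Tr(Q\Im G)^2=k^{-2}\sum_{a,b}(\Im T_{ab})^2$. Its diagonal part is $O_\prec(k^{-1})$. For the other terms it suffices, by symmetry, to take $\{a,b\}=\{k-1,k\}$. The corresponding $2\times2$ block of $T$ is the inverse of the matrix with entries $c\delta_{ab}+y_a^t(A_{k-2}-\ii\eta)^{-1}y_b$. Its diagonal entries are $\zeta_k+O_\prec(\eta^{-1/2})$, and its off-diagonal entry $Z$ is $O_\prec(\eta^{-1/2})$. Thus $T_{ab}=-Z/\zeta_k^2+O_\prec(\eta^{-1})$. Moreover $\E|Z|^2=\E\Im s_{k-2}/\eta$ and $\E Z^2=\E s_{k-2}'\prec\eta^{-3/2}$, so
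\[
\E(\Im T_{ab})^2=\frac{\alpha^2\Im\zeta_k}{2\eta}+O_\prec(\eta^{-3/2}).
\]
Here the exceptional event is controlled by $(\Im T_{ab})^2\le\Im T_{aa}\Im T_{bb}$. The three main terms cancel, and \eqref{Zbound} follows.

We may assume $\Im z>0$. In an eigenbasis of $A_k$, with eigenvalues $\lambda_i$, the function $e(z)$ equals $\sum_i(Q_{ii}-\alpha)/(\lambda_i-z)$ up to a constant. Let $p_i=\eta/(\lambda_i^2+\eta^2)$. Averaging over $U$ alone, we get
\[
\E_U|e(U+z)-e(U+z+\ii\eta)|\le C\log k\sum_i|Q_{ii}-\alpha|p_i .
\]
Let $K=k^{1/12}$. There are $O_\prec(K\eta)$ eigenvalues with $|\lambda_i|\le K\eta$, and $\sum_i(Q_{ii}-\alpha)^2p_i^2\le\mathcal Z$. By Cauchy--Schwarz, their contribution to the sum has expectation $O_\prec(K^{1/2}\eta^{-1/4})=O_\prec(K^{-1})$. The other eigenvalues contribute at most $2K^{-1}\Im(q+\alpha s)(\ii K\eta)\prec K^{-1}$. Since $e(U+z+\ii\eta)\prec\eta^{-1/2}$, the lemma follows.
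\end{proof}

\subsection{Loop equations}

\begin{proof}[Proof of Proposition \ref{rank}]
For a column $y=y_a$ we compute
\[
\operatorname{div}_y(Gy)=\Tr G-c^{-1}\big(\Tr G\cdot y^tGy+y^tG^2y\big),\qquad\nabla_ys(w)=-2c^{-1}G(w)^2y .
\]
Averaging over $a$ gives
\[
\frac1k\sum_a\big[y_a^tGy_a-\operatorname{div}_{y_a}(Gy_a)\big]=c\,(sq+q'+1),\qquad
\frac1k\sum_a(G(z)y_a)^t\nabla_{y_a}s(w)=-2c\,\partial_w\frac{q(z)-q(w)}{z-w}.
\]
Put $\hat s=s-\Re\zeta_k$. Gaussian integration by parts yields the exact identity
\[
\E\bigg[(sq+q'+1)(z)\prod_j\hat s(w_j)+2\sum_j\partial_{w_j}\frac{q(z)-q(w_j)}{z-w_j}\prod_{l\ne j}\hat s(w_l)\bigg]=0 .
\]
We shift all arguments by $U$ and substitute $q=\alpha(\hat s-\Re\zeta_k)+e$. Then
\[
sq+q'+1=\alpha\big(\hat s^2+\hat s'+(\Im\zeta_k)^2\big)+se+e' .
\]
By Cauchy's formula, derivatives and divided differences of $e(U+\cdot)$ on a compact subset of $\CC\setminus\R$ are bounded by the integral of $|e(U+\cdot)|$ over a larger one. Lemmas \ref{apriori} and \ref{weights} thus show that all terms containing $e$ tend to zero. Hence $\hat s(U+z/\Im\zeta_k)/\Im\zeta_k$ satisfies the hypotheses of Theorem \ref{thm BH}.
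\end{proof}

\section{The global scale and Gaussian overlaps}\label{sec global}

From now on (A)--(C) are in force. We write $H_n=W_n/\sqrt N$, $G_n(z)=(H_n-z)^{-1}$ and $m_n=\av{G_n}$. The ordered eigenvalues of $H_n$ are denoted by $\lambda_i$, and $(u_i)$ is an $\cF_n$-measurable orthonormal eigenbasis. Truncating $f$ at a level $\Lambda$ gives
\begin{equation}\label{trunc}
\Sigma_n=\Sigma_n^\le+\Sigma_n^>,\qquad0\le\Sigma_n^\le\le\Lambda,\qquad\Sigma_n^>\ge0,\qquad\av{\Sigma_n^>}\le\epsilon_\Lambda,
\end{equation}
where $\epsilon_\Lambda\to0$ as $\Lambda\to\infty$. In particular $\|\Sigma_n\|=o(N)$. Taking $B=vv^t$ in (B), we obtain
\begin{equation}\label{linear}
\frac1{N^2}\sum_{n<N}\sup_v\E(v^tx_{n+1})^2\to0,
\end{equation}
with the supremum over $\cF_n$-measurable vectors with $|v|\le1$.

\subsection{Comparison with a deformed GOE}
Let $V$ be a symmetric matrix with zero diagonal, whose rows below the diagonal are independent centred Gaussian vectors with covariances $(\Sigma_n-f_0)/N$. Let $\widetilde H$ be the sum of $V$ and an independent GOE matrix with off-diagonal variance $f_0/N$. We take both independent of $\cF_N$, and denote the resolvent of the minor $\widetilde H_n$ by $\widetilde G_n$.

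\begin{lemma}\label{swap}
Fix $z_1,z_2\in\CC\setminus\R$. Replacing $G_n$ by $\widetilde G_n$ changes $\av{AG_n(z_1)}$ and $\av{AG_n(z_1)AG_n(z_2)}$ by $o(1)$ in $L^1$, uniformly in $n\le N$ and in deterministic $A$ with $\|A\|\le1$.
\end{lemma}

\begin{proof}
We use Lindeberg's method and replace the rows of the lower triangle one at a time, beginning with the last. Consider the step for row $a$. Let $h$ be the diagonal entry and $\xi$ the rest of the $a$-th column of the current matrix. Let $G^\circ$ be the resolvent with index $a$ removed. It is the same before and after the step, and it depends only on $\cF_{a-1}$ and the later Gaussian rows. Schur's formula reads
\[
G=G^\circ-\frac{(e_a-G^\circ\xi)(e_a-G^\circ\xi)^t}{z-h+\xi^tG^\circ\xi}.
\]
The last term has rank one and norm at most $2/|\Im z|$, and its denominator has modulus at least $|\Im z|$. Each unnormalized trace thus differs from its value at $G^\circ$ by a bounded quantity. This quantity is a fixed continuous function of $h$ and of finitely many linear and quadratic forms in $\xi$, with coefficients of bounded norm built from $A$ and $G^\circ$.

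The coordinates of $\xi$ beyond $a$ are not changed by the step, and their squared norm has bounded mean. Condition on the later Gaussian rows. Both versions of row $a$ satisfy (B) and \eqref{linear}, the Gaussian one because $\|\Sigma_n\|_{\rm hs}=o(N)$. For all but $o(N)$ values of $a$, the arguments of the continuous function are therefore tight and change by $o(1)$ in probability. The total change of each trace is $o(N)$ in $L^1$.
\end{proof}

We recall the global law for the deformed GOE \cite{Pa,PS}. Condition on $V$. Let $\omega$ be the unique solution of $\omega=z+f_0\av{(V_n-\omega)^{-1}}$ in the half plane containing $z$, and put $M(z)=(V_n-\omega)^{-1}$. For fixed $z$,
\begin{equation}\label{pastur}
\av{A(\widetilde G_n(z)-M(z))}\to0\quad\text{in }L^1,\ \text{uniformly in $V$, $n$ and $\|A\|\le1$}.
\end{equation}
Write $M_j=M(z_j)$ and $K=\widetilde G_n(z_1)A\widetilde G_n(z_2)$. Integration by parts in the GOE variables, together with \eqref{pastur}, gives $\E\av{KB}=\av{M_1(A+f_0\E\av K)M_2B}+o(1)$ for bounded $B$. Taking $B=1$ and then $B=A$, we get
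\begin{equation}\label{two}
\E\big[\av{KA}\,\big|\,V\big]=\av{M_1AM_2A}+\frac{f_0\av{AM_1M_2}^2}{1-f_0\av{M_1M_2}}+o(1).
\end{equation}
For fixed $z_1,z_2$ the denominator is bounded away from zero, since $1-f_0\av{|M|^2}=\Im z/\Im\omega$.

Next we pass to a limit. Consider the measures $\varphi\mapsto\av{\varphi(V_n)}$ and $\varphi\mapsto\av{\Sigma_n\varphi(V_n)}$. Their means are tight by $\E\av{V^2}\le C$ and \eqref{trunc}. Resampling or adding a row changes a resolvent by a matrix of rank at most two. By \eqref{trunc} and the Efron--Stein inequality, their Stieltjes transforms thus concentrate, and they are asymptotically equicontinuous in $t=n/N$. It suffices to prove \eqref{concl} along a subsequence of any given subsequence. We may therefore assume that these measures converge in probability, uniformly in $t$, to deterministic measures $\mu_t^\circ,\nu_t^\circ$ that are weakly continuous in $t$. For $z\in\HH$ define $\omega=\omega(t,z)\in\HH$, $m$ and $g$ by
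\[
\omega=z+f_0m(t,z),\qquad m(t,z)=\int\frac{\mu_t^\circ(\mathrm dv)}{v-\omega},\qquad g(t,z)=\int\frac{\nu_t^\circ(\mathrm dv)}{v-\omega}.
\]
Lemma \ref{swap}, \eqref{trunc} and \eqref{pastur} give, for fixed $z$ and uniformly in $n$,
\begin{equation}\label{global}
m_n(z)-m(n/N,z)\to0,\qquad\av{\Sigma_nG_n(z)}-g(n/N,z)\to0\qquad\text{in }L^1 .
\end{equation}

By Biane's theorem \cite{Bi}, $m(t,\cdot)$ is the Stieltjes transform of a continuous density $\rho(t,\cdot)$ of mass $t$, and $\omega(t,\cdot)$ extends continuously to $\R$. We call
\[
\cB:=\{(t,E)\in(0,1)\times\R:\rho(t,E)>0\}
\]
the bulk. At a point of $\cB$ we have $\Im\omega>0$ and $f_0\int|v-\omega|^{-2}\dd\mu_t^\circ=1$. Hence
\begin{equation}\label{stab}
\Re\Big(1-f_0\int\frac{\mathrm d\mu_t^\circ}{(v-\omega)^2}\Big)=2f_0(\Im\omega)^2\int\frac{\mathrm d\mu_t^\circ}{|v-\omega|^4}>0 .
\end{equation}
By the implicit function theorem, $\cB$ is open, and $\omega,m,g$ extend across it holomorphically in $z$ and continuously in $(t,z)$. On $\cB$ we set
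\[
\sigma:=\frac{\Im g}{\Im m}\ge f_0,\qquad\zeta:=\frac{E+g}\sigma,\qquad c:=\zeta-m .
\]
Note that $\Im\zeta=\pi\rho$ and that $c$ is real. In what follows, $J\times I$ is an arbitrary compact rectangle in $\cB$ with nonempty interior.

\subsection{Quantum ergodicity and weak delocalization}
As in \cite{CES}, we control eigenvectors by a product of two resolvents. For our purposes the global scale suffices.

\begin{lemma}\label{QE}
For fixed $K$, uniformly in $t=n/N\in J$,
\[
\E\frac1N\sum_{\substack{\lambda_i,\lambda_j\in I\\|i-j|\le K}}\big|u_i^t\Sigma_nu_j-\sigma(t,\lambda_i)\delta_{ij}\big|\to0,\qquad
\E\frac1N\sum_{\lambda_i\in I}\|u_i\|_4^4\to0 .
\]
\end{lemma}

\begin{proof}
Fix $z=E+\ii\eta$ with $E\in I$ and small $\eta>0$. For a deterministic real symmetric $A$ with $\|A\|\le\Lambda$, put
\[
\bar A=\frac{\E\av{A\Im\widetilde G_n(z)}}{\E\av{\Im\widetilde G_n(z)}} .
\]
The Efron--Stein inequality and \eqref{pastur} give $\av{(A-\bar A)\Im M}\to0$ in probability. Since $\Im M=\Im\omega\,|M|^2$, also $\av{(A-\bar A)|M|^2}\to0$.

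Apply \eqref{two} to $A-\bar A$ with $z_1,z_2\in\{z,\bar z\}$. If $z_1\ne z_2$, the fraction tends to zero. If $z_1=z_2$, its denominator is bounded below independently of $\eta$ by \eqref{stab}. Also $\|M\|\le1/\Im\omega\le C$. The last two statements hold with probability tending to one. Lemma \ref{swap} now gives $\E\av{[(A-\bar A)\Im G_n(z)]^2}\le C\Lambda^2+o(1)$, and therefore
\begin{equation}\label{window}
\E\frac1N\sum_{\lambda_i,\lambda_j\in[E-\eta,E+\eta]}\big(u_i^tAu_j-\bar A\delta_{ij}\big)^2\le C\Lambda^2\eta^2+o(1).
\end{equation}
We sum this bound over a partition of $I$ into $O(1/\eta)$ intervals of length at most $\eta$. Only $O(K^2/\eta)$ pairs with $|i-j|\le K$ meet two different intervals.

For $A=\Sigma_n^\le$ we have $\bar A=\sigma(t,E)+O(\epsilon_\Lambda+\eta)+o(1)$, because $\av{\Sigma_n^>\Im M}\le\epsilon_\Lambda\|M\|$. By positivity, $\Sigma_n^>$ contributes at most $(2K+1)\epsilon_\Lambda$ to the first sum in the lemma. That sum is thus at most $C_K(\Lambda\sqrt\eta+\epsilon_\Lambda)+o(1)$. We let $N\to\infty$, $\eta\to0$ and $\Lambda\to\infty$ in this order.

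For the second claim, average \eqref{window} over diagonal matrices $A$ with independent uniform signs. The mean of $(u_i^tAu_i)^2$ is $\|u_i\|_4^4$, and the mean of $\bar A^2$ is $O(N^{-1}\eta^{-2})$. The second sum is therefore at most $C\eta+o(1)$.
\end{proof}

\subsection{Overlaps with the next rows}
From now on we choose $n$ uniformly subject to $t=n/N\in J$, and $E$ uniformly in $I$, independently of each other and of everything else. Probability and expectation including these choices are denoted by $\P^*$ and $\E^*$. For fixed $k$ define
\[
\xi_i:=(u_i^tx_{n+1},\dots,u_i^tx_{n+k})\in\R^k,\qquad R_n(z):=z-h+\frac1N\sum_i\frac{\xi_i\xi_i^t}{\lambda_i-z},
\]
where $h$ is the lower right $k\times k$ corner of $H_{n+k}$. By Schur's formula,
\begin{equation}\label{schur}
m_{n+k}=m_n-N^{-1}(\log\det R_n)' .
\end{equation}
Assumption (B) shows that $\E^*N^{-1}\sum_i|\xi_i|^2$ is bounded. Using (B) and \eqref{global} on the diagonal and \eqref{linear} off the diagonal, we obtain for fixed $z\in\HH$ that
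\begin{equation}\label{Rglobal}
h\to0,\qquad R_n(z)-\big(z+g(t,z)\big)\to0\qquad\text{in $\P^*$-probability}.
\end{equation}

\begin{lemma}[Gaussian overlaps]\label{PT}
Fix $k$ and $K$. With $\P^*$-probability tending to one, the following holds for all but $o(N)$ indices $i$ with $\lambda_i\in I$. Conditionally on $\cF_n$, the law of $(\xi_i,\dots,\xi_{i+K})$ is within weak distance $o(1)$ of the centred Gaussian law with covariance $\sigma(t,\lambda_i)$ times the identity.
\end{lemma}

\begin{proof}
A fixed linear functional of $(\xi_i,\dots,\xi_{i+K})$ has the form $\sum_{a\le k}\theta_av_{i,a}^tx_{n+a}$. Here the $\theta_a$ are fixed, and $v_{i,a}$ is a unit vector that is a fixed linear combination of $u_i,\dots,u_{i+K}$. For fixed $a$ these vectors are orthonormal as $i$ runs through a residue class modulo $K+1$. By Lemma \ref{QE}, all but $o(N)$ of them satisfy $\|v_{i,a}\|_\infty=o(1)$ and $v_{i,a}^t\Sigma_nv_{i,a}=\sigma(t,\lambda_i)+o(1)$.

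We apply (C) successively to $x_{n+k},\dots,x_{n+1}$. This shows that the conditional characteristic function of the functional differs from $\exp(-\sigma(t,\lambda_i)\sum_a\theta_a^2/2)$ by $o(1)$, in the mean over $\P^*$ and $i$. Now integrate over the functional with a Gaussian weight. The resulting $L^1$ distance between characteristic functions metrizes weak convergence, so Markov's inequality completes the proof.
\end{proof}

\section{The conservation law and proof of the local law}\label{sec local}

Throughout this section $\eta=\eta_N$ is an arbitrary sequence with $\eta\to0$ and $N\eta\to\infty$.

\begin{theorem}[Local law]\label{local}
We have $m_n(E+\ii\eta)-m(t,E)\to0$ in $\P^*$-probability.
\end{theorem}

\subsection{An affine relation on small scales}
We first express $R_n$ through $m_n$, without yet controlling either of them.

\begin{lemma}\label{affine}
For fixed $k$ we have, in $\P^*$-probability,
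\[
R_n(E+\ii\eta)-\sigma(t,E)\big(c(t,E)+m_n(E+\ii\eta)\big)\to0 .
\]
\end{lemma}

\begin{proof}
We omit $t$ from the notation. Let $0\le\chi\le1$ be smooth, equal to one near $I$, and supported in a compact interval $I'$ with $J\times I'\subset\cB$. By (B) and \eqref{global}, the mean of $N^{-1}\sum_i\chi(\lambda_i)|\xi_i|^2$ is $k\E^*\int\chi\sigma\rho+o(1)$. Lemma \ref{PT} identifies the limit of the same mean with $|\xi_i|^2$ truncated at $\Lambda$. Subtracting the two, we find
\begin{equation}\label{UI}
\lim_{\Lambda\to\infty}\limsup_{N\to\infty}\E^*\frac1N\sum_i\chi(\lambda_i)\big(|\xi_i|^2-\Lambda\big)_+=0 .
\end{equation}

Put $e_i=\chi(\lambda_i)(\xi_i\xi_i^t-\sigma(\lambda_i))$. We claim that
\begin{equation}\label{L1}
\E^*\int_\R\bigg\|\frac1N\sum_i\frac{\eta\,e_i}{(\lambda_i-x)^2+\eta^2}\bigg\|\dd x\to0 .
\end{equation}
Divide the indices with $\lambda_i\in I'$ into consecutive blocks of length $K$. The blocks whose eigenvalues span more than $K^2/N$, and a possible incomplete block, contain $O(N/K+K)$ indices. By \eqref{UI}, their contribution vanishes as $N\to\infty$ and then $K\to\infty$. In each remaining block we move all eigenvalues to one point, at a total cost $O(K^2/(N\eta))$. What is left is at most $\pi N^{-1}\sum_{\rm blocks}\|\sum_{i\in{\rm block}}e_i\|$. By Lemma \ref{PT} and \eqref{UI}, this has mean $O(K^{-1/2})+o(1)$. This proves \eqref{L1}.

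By the weak $L^1$ inequality for the Hilbert transform \cite{Ga}, \eqref{L1} implies that $N^{-1}\sum_ie_i/(\lambda_i-z)\to0$ in $\P^*$-probability at $z=E+\ii\eta$. Subtracting this sum from $R_n(z)-\sigma(E)m_n(z)$ leaves
\[
z-h+\frac1N\sum_i\frac{1-\chi(\lambda_i)}{\lambda_i-z}\,\xi_i\xi_i^t+\frac1N\sum_i\frac{\chi(\lambda_i)\sigma(\lambda_i)-\sigma(E)}{\lambda_i-z}.
\]
Both kernels are uniformly bounded and vanish at infinity. As $\eta\to0$ they converge uniformly outside any neighbourhood of $E$, where the limiting measures have no atom. We may thus pass to the limit by \eqref{global} and \eqref{Rglobal}. The measure with Stieltjes transform $g$ has density $\sigma\rho$ on $I'$, so the limit is $E+g(E)-\sigma(E)m(E)=\sigma(E)c(E)$.
\end{proof}

\subsection{A bilinear estimate}
Fix a smooth compactly supported function $\chi\ge0$ on $\CC$ with $\chi\ge1$ on $[-1,1]$. For $E_0\in\R$ and $r>0$ put $\chi_r(z)=\chi((z-E_0)/r)$. Let $P_r$ be the harmonic measure on $\R$ seen from $E_0+\ii r$. For harmonic functions $a,b$ on $\HH$ with values in $[0,\pi]$, smooth up to the boundary, define
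\[
\cI(a,b):=\int_\HH\chi_r\,\big(\cos a\;\partial_yb+\sin a\;\partial_xb\big)\dd x\dd y .
\]

\begin{lemma}\label{pairing}
We have $|\cI(a,b)-\cI(a,a)|\le Cr\,\|a-b\|_{L^2(P_r)}$.
\end{lemma}

\begin{proof}
By scaling we may take $E_0=0$ and $r=1$. The function $\Phi=(\partial_y+\ii\partial_x)(b-a)$ is holomorphic, and the difference in question is the real part of
\[
\int_\HH\chi e^{-\ii a}\Phi=2\ii\int_\HH y\,\Phi\;\bar\partial(\chi e^{-\ii a}).
\]
This identity follows by integrating $\bar\partial(y\chi e^{-\ii a}\Phi)$ over $\HH$. Its right side is bounded by $C\int y|\nabla(b-a)|(1+|\nabla a|)$, with the integral taken over $\HH\cap\operatorname{supp}\chi$. On this set the Green function of $\HH$ with pole at $\ii$ is at least $y/C$. The Littlewood--Paley identity \cite{Ga} hence gives $\int y|\nabla u|^2\le C\|u\|_{L^2(P_1)}^2$ for bounded harmonic $u$. We conclude by Cauchy--Schwarz, using this bound for $u=b-a$ and $u=a$.
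\end{proof}

\subsection{Proof of Theorem \ref{local}}
Write $F_n$ for the scalar Nevanlinna function $R_n$ with $k=1$. Fix $(t_0,E_0)\in J\times I$ and a small $r>0$. Put $c_0=c(t_0,E_0)$, $\zeta_0=\zeta(t_0,E_0)$ and $\theta_0=\arg\zeta_0$. On the closed upper half plane define
\[
s_n(z):=c_0+m_n(z+\ii\eta),\qquad a_n(z):=\arg s_{n+1}(z),\qquad b_n(z):=\arg F_n(z+\ii\eta).
\]
Let $n_0=\lfloor t_0N\rfloor$ and $n_1=\lfloor(t_0+r)N\rfloor$. We denote by $\E_r$ the expectation combined with the average over $n_0\le n<n_1$. The symbol $o_r(1)$ stands for a quantity that vanishes as $N\to\infty$ and then $r\to0$, uniformly in $(t_0,E_0)$. We will repeatedly use that $c_0+m(t,z)=\zeta_0+o_r(1)$ when $|t-t_0|\le r$ and $|z-E_0|\le Cr$.

\subsubsection*{Step 1: The discrete conservation law}
By \eqref{schur} and the Cauchy--Riemann equations,
\[
s_{n+1}-s_n=-N^{-1}(\partial_yb_n+\ii\,\partial_xb_n).
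\]
The convexity of the modulus gives
\[
|s_{n+1}|-|s_n|\le\Re\big[e^{-\ii a_n}(s_{n+1}-s_n)\big]=-N^{-1}\big(\cos a_n\,\partial_yb_n+\sin a_n\,\partial_xb_n\big).
\]
We integrate against $\chi_r$ and sum over $n$ to obtain
\[
\frac1N\sum_{n_0\le n<n_1}\cI(a_n,b_n)\le\int_\HH\chi_r\big(|s_{n_0}|-|s_{n_1}|\big)\dd x\dd y .
\]
Stieltjes transforms of measures of mass at most one are uniformly bounded in $L^{3/2}$ on bounded subsets of $\CC$. We may therefore pass to the limit on the right side by the global law \eqref{global}. The result is $r^2o_r(1)$, so
\begin{equation}\label{step1}
r^{-1}\E_r\cI(a_n,b_n)\le o_r(1).
\end{equation}

\subsubsection*{Step 2: Coercivity}
The integrand of $\cI(a,a)$ is $\chi_r(\partial_y\sin a-\partial_x\cos a)$. Integration by parts gives
\[
\cI(a,a)=\int_\R\chi_r(\sin\theta_0-\sin a)\dd x-\int_\HH\Big[\partial_y\chi_r\,(\sin a-\sin\theta_0)-\partial_x\chi_r\,(\cos a-\cos\theta_0)\Big]\dd x\dd y .
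\]
For $a=a_n$ the area integral has mean $r\,o_r(1)$, by \eqref{global} and bounded convergence. For uniformly bounded harmonic functions, convergence in $\HH$ implies weak convergence of the boundary values. Hence also $\E_r\int_\R\chi_r(a_n-\theta_0)\dd x=r\,o_r(1)$. Strict concavity gives
\[
\sin\theta_0-\sin a+(a-\theta_0)\cos\theta_0\ge(a-\theta_0)^2/C\qquad(0\le a\le\pi),
\]
uniformly for $\theta_0$ in compact subsets of $(0,\pi)$. We conclude that
\begin{equation}\label{step2}
\E_r\frac1r\int_{E_0-r}^{E_0+r}(a_n(x)-\theta_0)^2\dd x\le Cr^{-1}\E_r\cI(a_n,a_n)+o_r(1).
\end{equation}

\subsubsection*{Step 3: Comparison of the two arguments}
The interval $|x-E_0|\le\sqrt r$ has $P_r$-measure $1-O(\sqrt r)$. We apply Lemma \ref{affine} in a slightly larger rectangle and use $|s_{n+1}-s_n|\le1/(N\eta)$. On this interval we get, in probability under $\E_r$ and $P_r$,
\[
\frac{F_n(x+\ii\eta)}{\sigma(t,x)}-s_{n+1}(x)=c(t,x)-c_0+o(1)=o_r(1).
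\]
It remains to exclude that $s_{n+1}(x)$ is small. The positive harmonic function $\Re(-\ii s_{n+1})^{-1/2}$ is at least $|2s_{n+1}|^{-1/2}$. Therefore, for every $\delta>0$,
\[
P_r\big(|s_{n+1}|\le\delta\big)\le\bigg(\frac{2\delta}{|s_{n+1}(E_0+\ii r)|}\bigg)^{1/2}.
\]
By \eqref{global}, this is at most $C\sqrt\delta$ with probability tending to one. Since $a_n$ and $b_n$ are bounded, it follows that
\begin{equation}\label{step3}
\E_r\|a_n-b_n\|_{L^2(P_r)}^2=o_r(1).
\end{equation}

\subsubsection*{Step 4: Conclusion}
Lemma \ref{pairing} and \eqref{step1}--\eqref{step3} give
\[
\E_r\frac1r\int_{E_0-r}^{E_0+r}(b_n(x)-\theta_0)^2\dd x=o_r(1).
\]
The function $b_n$ depends neither on $(t_0,E_0)$ nor on $r$. Covering $J\times I$ by $O(r^{-2})$ boxes and letting $r\to0$, we find
\[
\E^*\big(b_n(E)-\arg\zeta(t,E)\big)^2\to0 .
\]
This holds for every compact rectangle in $\cB$, so also $\E_r\|b_n-\theta_0\|_{L^2(P_r)}^2=o_r(1)$. The function $\log F_n(\cdot+\ii\eta)$ has bounded imaginary part $b_n$. Its real and imaginary parts therefore have the same variance under $P_r$. Its mean under $P_r$ is its value at $E_0+\ii r$, which by \eqref{Rglobal} is $\log(\sigma\zeta)(t_0,E_0)+o_r(1)$ in probability. A second covering shows that $F_n(E+\ii\eta)-(\sigma\zeta)(t,E)\to0$ in $\P^*$-probability. By Lemma \ref{affine} this is the assertion of the theorem.\qed

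\section{Universality}\label{sec univ}

We first identify the local process at a typical energy, and then pass to the gaps.

\begin{proposition}\label{annealed}
Under $\P^*$, the point process $\Xi_{n,E}:=\sum_i\delta_{N\rho(t,E)(\lambda_i-E)}$ converges in law to $\Sine$.
\end{proposition}

\begin{proof}
Put $d_i=N(\lambda_i-E)$, $c=c(t,E)$ and $\sigma=\sigma(t,E)$. Define $s_0$ and $R$ by \eqref{ideal}, with a Gaussian matrix $Y$ independent of $H_n$. Thus $s_0(w)=c+m_n(E+w/N)$. Let $\widehat R(w)=R_n(E+w/N)/\sigma$. By \eqref{schur},
\begin{equation}\label{true}
c+m_{n+k}(E+w/N)=s_0(w)-(\log\det\widehat R)'(w).
\end{equation}

First let $k$ be fixed. We show that $(t,E,s_0,\widehat R)$ and $(t,E,s_0,R)$ have the same subsequential limit laws, for locally uniform convergence on $\HH$. The second family is tight. Indeed, $s_0(\ii)$ is tight by the weak $L^1$ inequality, the entries of $R(\ii)-s_0(\ii)$ have conditional variance $O(\Im s_0(\ii))$, and Nevanlinna functions that are bounded at one point form a normal family. It suffices to compare the values at finitely many points $w$. For large $\kappa$ write
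\[
\widehat R(w)=\widehat R(\ii\kappa)+\sum_i\frac{\xi_i\xi_i^t}\sigma\Big(\frac1{d_i-w}-\frac1{d_i-\ii\kappa}\Big)+o(1).
\]
The same formula holds for $R$, with the rows of $Y$ in place of $\xi_i/\sqrt\sigma$. We compare the terms as follows.
\begin{itemize}
\item Both $\widehat R(\ii\kappa)-s_0(\ii\kappa)$ and $R(\ii\kappa)-s_0(\ii\kappa)$ tend to zero in probability as $N\to\infty$ and then $\kappa\to\infty$. For $\widehat R$ this is Lemma \ref{affine}, which holds for every admissible sequence $\eta_N$. For $R$ the conditional variance is $O(\Im s_0(\ii\kappa)/\kappa)$, whose mean over $E$ is $O(1/\kappa)$.
\item The terms with $|d_i|>K$ contribute at most $C_\kappa/K$ in mean, as one sees by integrating over $E$.
\item The indices with $|d_i|\le K$ are consecutive, and their number has mean $O(K)$. The probability that $E$ lies within $K/N$ of one of the $o(N)$ exceptional eigenvalues of Lemma \ref{PT} is $o(1)$. Conditionally on $n$, $E$ and $\cF_n$, the corresponding vectors $\xi_i/\sqrt\sigma$ are thus asymptotically independent standard Gaussians.
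\end{itemize}
This proves that the limit laws agree.

By Theorem \ref{local}, every limit of $s_0$ satisfies $s_0(\ii\kappa)\to\zeta$ in probability as $\kappa\to\infty$, so it has infinitely many poles. Any $k$ of them make $\Im R$ positive definite almost surely. The limit of $\det R$ therefore has no zeros in $\HH$, and the map $(s_0,R)\mapsto s_0-(\log\det R)'$ is almost surely continuous at the limit. Convergence of Nevanlinna functions implies vague convergence of their measures. Hence, for fixed $k$, the poles of \eqref{true} and those of the function $s$ in \eqref{ideal} have asymptotically the same law, jointly with $(t,E)$. This remains true after the independent shift $U$ of Proposition \ref{rank}.

By a diagonal argument, the last statement persists for some $k=k_N\to\infty$ with $k_N=o(N)$. Theorem \ref{local} gives $s_0(k_Nw)-\zeta(t,E)\to0$ in probability for each $w\in\HH$, since shifting $E$ by $o(1)$ changes its law by $o(1)$ in total variation. By normality the convergence is locally uniform in $w$. We apply Proposition \ref{rank} conditionally on $n$, $E$ and $H_n$; by a subsequence argument it is uniform for $\zeta$ in compact subsets of $\HH$. It follows that the eigenvalues of $H_{n+k}$, centred at $E+U/N$ and multiplied by $N\rho(t,E)$, converge to $\Sine$. Finally, the laws of $(n+k,E+U/N)$ and $(n,E)$ differ by $o(1)$ in total variation, and $\rho$ is continuous on $\cB$.
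\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $\widetilde\gamma_i=N\rho(t,\lambda_i)(\lambda_{i+1}-\lambda_i)$ and $\varphi\in C_c(\R^p)$. For a configuration $\Xi$, evaluate $\varphi$ on the $p$ gaps following each point in $[0,\ell]$, sum over these points and divide by $\ell$. Call the result $\Phi_\ell(\Xi)$. For fixed $\ell$, Fubini's theorem and \eqref{global} give
\[
\frac1N\sum_{\lambda_i\in I}\varphi(\widetilde\gamma_i,\dots,\widetilde\gamma_{i+p-1})=\int_I\rho(t,E)\,\Phi_\ell(\Xi_{n,E})\dd E+o(1)
\]
in $L^1$, and likewise $\E^*\Xi_{n,E}([0,\ell])\to\ell$. Together with Proposition \ref{annealed}, the latter shows that $\Xi_{n,E}([0,\ell])$ is uniformly integrable. Hence so is $\Phi_\ell(\Xi_{n,E})$, and
\[
\E^*\big|\Phi_\ell(\Xi_{n,E})-\cG_{\rm GOE}(\varphi)\big|\to\E\big|\Phi_\ell(\Sine)-\cG_{\rm GOE}(\varphi)\big| .
\]
By the ergodic theorem, the right side tends to zero as $\ell\to\infty$. Consequently
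\begin{equation}\label{gaps}
\E^*\bigg|\frac1N\sum_{\lambda_i\in I}\Big(\varphi(\widetilde\gamma_i,\dots,\widetilde\gamma_{i+p-1})-\cG_{\rm GOE}(\varphi)\Big)\bigg|\to0 .
\end{equation}

Next we replace $\widetilde\gamma_i$ by $\gamma_i$. Since $L=o(N)$, the global law gives $\max_{\lambda_i\in I}(\lambda_{i+L}-\lambda_i)\to0$ in probability. In particular $N^{-1}\sum_{\lambda_i\in I}\widetilde\gamma_i$ is a Riemann sum for $\int_I\rho$. The empirical mean of the $\widetilde\gamma_i$ thus tends to one, which is also the mean of their limit law. They are therefore uniformly integrable under the empirical measure, in probability.

The gap sequence of $\Sine$ is ergodic. By \eqref{gaps}, averages of $K$ consecutive $\widetilde\gamma_i$ are hence close to one in the empirical $L^1$ sense when $K$ is large. By the triangle inequality the same holds for averages of $L$ consecutive terms, as $L\to\infty$. It follows that $N\rho(t,\lambda_i)(\lambda_{i+L}-\lambda_i)/L\to1$ for all but $o(N)$ indices with $\lambda_i\in I$. So \eqref{gaps} holds with $\gamma_i$ in place of $\widetilde\gamma_i$.

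Finally, $\int_\cB\rho=1/2=\lim N^{-2}\sum_{n\le N}n$. For any $\epsilon>0$, finitely many disjoint rectangles in $\cB$ therefore account for all but $\epsilon N^2$ of the pairs $(n,i)$, in mean. Summing \eqref{gaps} over these rectangles and letting $\epsilon\to0$, we obtain
\[
\frac1N\sum_{n\le N}\frac nN\,\E\big|\cG(W_n)(\varphi)-\cG_{\rm GOE}(\varphi)\big|\to0 .
\]
Countably many such $\varphi$ determine weak convergence, and \eqref{concl} follows.
\end{proof}

\appendix
\section{Verification of the assumptions on the rows}\label{app}

For vectors $x,\tilde x\in\R^n$ and an orthonormal family $(v_i)$ we have
\begin{equation}\label{perturb}
\|xx^t-\tilde x\tilde x^t\|_1\le|x-\tilde x|\big(|x|+|\tilde x|\big),\qquad\sum_i|v_i^t(x-\tilde x)|\le\sqrt n\,|x-\tilde x| .
\end{equation}
In checking (B) and (C) we may thus replace a row by any approximation with a small mean square error per coordinate.

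\subsection{Stationary sequences}
Assume (TT) and let $\cT_j=\sigma(X_i:i\le j)$. We take $\cF_n=\cT_{n(n+1)/2}$ and let $\Sigma_n$ be the covariance matrix of $x=(X_1,\dots,X_n)$. Then (A) holds, and the diagonal term in (B) is bounded. By stationarity it suffices to show that the suprema in (B) and (C) are $o(n)$ for the vector $x$ and the $\sigma$-algebra $\cT_0$. In (C) this is understood as $n\to\infty$ and then $\delta\to0$. We use a martingale approximation in the spirit of \cite{Go,PW,MP}.

By the reverse martingale theorem and the triviality of the tail,
\begin{equation}\label{tail}
\E[Z\,|\,\cT_{-d}]\to\E Z\quad\text{in }L^p\text{ as }d\to\infty,\qquad Z\in L^p,\quad p=1,2 .
\end{equation}
Fix $\epsilon\in(0,1)$ and cut $x$ into blocks of length $\ell$. Let $Y_b$ equal the $b$-th block if its norm is at most $\Lambda$, and zero otherwise. Put
\[
Z_b=Y_b-\E[Y_b\,|\,\cT_{(b-1)\ell}],\qquad\Gamma=\E Z_bZ_b^t .
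\]
The $Z_b$ are bounded stationary martingale differences. Let $\tilde x$ be their concatenation, with zeros in the last incomplete block. By \eqref{tail} we have $\sum_{j\le\ell}\E(\E[X_j|\cT_0])^2=o(\ell)$. For every large $\ell$ we can therefore choose $\Lambda$ such that $\E|x-\tilde x|^2\le\epsilon^2n$, both for $n=\ell$ and for all large $n$. By \eqref{perturb}, the block diagonal covariance $\widetilde\Sigma=\bigoplus_b\Gamma$ of $\tilde x$ satisfies $\|\widetilde\Sigma-\Sigma_n\|_1\le C\epsilon n$.

Let $B$ be $\cT_0$-measurable with $\|B\|\le1$. We may take it real symmetric. In block notation,
\[
\tilde x^tB\tilde x-\Tr\widetilde\Sigma B=\sum_b\Tr B_{bb}(Z_bZ_b^t-\Gamma)+2\sum_bZ_b^t\sum_{b'<b}B_{bb'}Z_{b'} .
\]
The terms of the first sum are bounded. By \eqref{tail}, the expectation of the product of two of them tends to zero with their distance, uniformly in $B$. The first sum thus has second moment $o(n^2)$. Using the orthogonality of martingale differences twice, we see that the second sum has second moment at most $C_\Lambda\E\|B\|_{\rm hs}^2\le C_\Lambda n$. Since $\epsilon$ is arbitrary, (B) follows.

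By duality, the bound just proved says that $\E\|\E[xx^t|\cT_0]-\Sigma_n\|_1=o(n)$. We use this with $n=\ell$. If $\ell$ is large enough, the conditional covariances $\Gamma_b=\E[Z_bZ_b^t\,|\,\cT_{(b-1)\ell}]$ then satisfy $\E\|\Gamma_b-\Gamma\|_1\le C\epsilon\ell$.

Let $v$ be a $\cT_0$-measurable unit vector with $\|v\|_\infty\le\delta$ and blocks $v^{(b)}$. Replace the $Z_b$ by independent Gaussian vectors of covariance $\Gamma$, starting from the last. A Taylor expansion in each step gives
\[
\Big|\E\big[e^{\ii\theta v^t\tilde x}\,\big|\,\cT_0\big]-e^{-\theta^2v^t\widetilde\Sigma v/2}\Big|
\le\theta^2\sum_b\E\Big[\big|(v^{(b)})^t(\Gamma_b-\Gamma)v^{(b)}\big|\,\Big|\,\cT_0\Big]+C_{\theta,\ell,\Lambda}\,\delta .
\]
We sum over an orthonormal family and use $\sum_i|v_i^tBv_i|\le\|B\|_1$. Together with \eqref{perturb}, this bounds the supremum in (C) by $(C_\theta\epsilon+C_{\theta,\ell,\Lambda}\delta)n$. Letting $\delta\to0$ and then $\epsilon\to0$ proves (C).

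\subsection{Small relative entropy}
Assume (RE), and take $\cF_n=\sigma(W_n)$ and $\Sigma_n=1$. Let $r\in\R^{n+1}$ be row $n+1$ of the lower triangle, including its diagonal entry. Let $h_n$ be the expected relative entropy of the conditional law of $r$ given $\cF_n$, with respect to the law of this row under $\mathbf Q_N$. The chain rule gives $\sum_nh_n=o(N^2)$.

Marton's inequality \cite{Ma} states that a law with relative entropy $h$ with respect to a product measure on $d$ coordinates can be coupled to that measure with mean Hamming distance at most $\sqrt{dh/2}$. We apply it conditionally on $\cF_n$. This gives a Wigner row $\tilde r$, independent of $\cF_n$, that differs from $r$ in at most $\sqrt{Nh_n}$ coordinates on average.

Choose $\delta>0$ such that $\E e^{\delta w^2}<\infty$ for both entry distributions. The variational formula for the relative entropy gives
\[
\delta\E\sum_jr_j^2\,\mathbf 1(|r_j|>\Lambda)\le h_n+N\epsilon_\Lambda,
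\]
where $\epsilon_\Lambda\to0$ as $\Lambda\to\infty$. The same bound holds for $\tilde r$. Hence
\[
\E|r-\tilde r|^2\le4\Lambda^2\sqrt{Nh_n}+C(h_n+N\epsilon_\Lambda),
\]
and so $N^{-2}\sum_n\E|r-\tilde r|^2\to0$. The rows $\tilde r$ satisfy (B) and (C), by the i.i.d.\ case of the preceding subsection applied conditionally on $\cF_n$. By \eqref{perturb}, so do the rows of $W$.

\end{document}
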